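# Attractors and decay of geometry for unimodal maps of class $C^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve Milnor's problem on attractors for $C^2$ unimodal maps whose critical point has order 2, or more generally order at most an absolute constant $\ell_0>2$. The earlier solutions need three derivatives, and the statement is false in every class $C^{1+\alpha}$ with $\alpha<1$. For order 2 we also find the optimal rate of decay of geometry, which is that of the Fibonacci map. The proofs are real, and rest on a single inequality for the derivative along the critical orbit.

## §1. Introduction.

Let $f$ be a unimodal map of a compact interval, with turning point $c$. We call $f$ a *$C^2$ map of order $\ell>1$* if it is $C^2$ with $f'\neq0$ away from $c$, and
$$f(x)=f(c)\pm|\phi(x)|^\ell$$
near $c$, where $\phi$ is a $C^2$ diffeomorphism with $\phi(c)=0$. This is the standard non-flatness condition [MS]. The quasi-quadratic maps of Lyubich [L1] satisfy it with $\ell=2$.

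**Theorem on the Attractor.** *There is an absolute constant $\ell_0>2$ with the following property. If $f$ is a $C^2$ map of order $\ell\le\ell_0$, then for Lebesgue almost every $x$ the limit set $\omega(x)$ is*

1. *a periodic orbit, or*
2. *a cycle of intervals, or*
3. *a solenoidal (Feigenbaum-like) Cantor set.*

For arbitrary $\ell$, the only other possibility is a *wild attractor*. This is a minimal, non-solenoidal Cantor set containing $c$ which equals $\omega(x)$ for a set of $x$ of positive measure. So what has to be proved is the following.

**Theorem A.** *A $C^2$ map of order $\ell\le\ell_0$ has no wild attractor. In particular, if it is topologically exact, then almost every orbit is dense.*

Theorem A comes from the geometry of the principal nest $I^0\supset I^1\supset\dots$, where $I^{j+1}$ is the central domain of the first return map to $I^j$. Let $T_0=I^0$, and let $T_n$ be the interval of the nest which follows the $n$th non-central return. Let $K_n\supset T_{n+1}$ be the central domain of $T_n$. The scaling factors are
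$$\mu_n=|T_{n+1}|/|T_n|\ \le\ \nu_n=|K_n|/|T_n| .$$

**Theorem B.** *Let $f$ be an at most finitely renormalizable $C^2$ map of order $\ell$, with $c$ recurrent and not periodic.*

*(i) For every $\beta>0$ there is $\epsilon>0$, depending only on $\beta$, such that $\limsup\nu_n\le\beta$ whenever $\ell\le2+\epsilon$. In particular, $\nu_n\to0$ if $\ell\le 2$.*

*(ii) If $\ell=2$, then*
$$\mu_{n-1}\nu_n^2\le2^{-n+o(n)},\qquad \nu_n\le 2^{-n/4+o(n)},\qquad |T_n|\le2^{-n^2/6+o(n^2)} .$$
*The exponents in the first and third estimates are optimal.*

The smoothness in Theorem A cannot be lowered in the Hölder scale.

**Theorem C.** *There is a topologically exact unimodal map of $[0,1]$ which is $C^{1+\alpha}$ for every $\alpha<1$, equals $4x(1-x)$ near its only critical point, and has a minimal Cantor set of positive measure.*

The paper is organized as follows. §2 describes the branches that we use. In §3 we prove a Schwarz lemma for them. The errors allowed by $C^2$ smoothness accumulate over arbitrarily many returns, but they are paid for by the expansion at the visits near $c$.

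In §4 we prove the main inequality (Lemma 4.2) and Theorem B(i). No starting condition is needed, and a central cascade of any length is handled by one telescoping product. §5 gives the sharp rate, §6 derives Theorem A, and §7 contains the example.

**Remarks. 1.** The problem was posed by Milnor [Mi]. Lyubich [L1], [L2] solved it for negative Schwarzian derivative and $\ell=2$, and proved exponential decay at an unspecified rate; see also [GSS2]. For $C^3$ maps it was solved by Graczyk, Sands and Świątek [GSS1] when $\ell=2$, by Shen [Sh] when $\ell\le2$, and by Li and Shen [LS] when $\ell\le2+\epsilon$. The passage to $C^3$ rests on Kozlovski's recovery of negative Schwarzian derivative [Ko]. Todd [T] obtained cross-ratio estimates of that kind in class $C^{2+\eta}$.

**2.** Several ideas are borrowed. The first purely real proof of decay of geometry is Shen's [Sh]. Derivatives at closest returns were used for the Fibonacci map in [KN]. Lemma 3.1 is an infinitesimal form of the usual $C^2$ cross-ratio estimate [MS], [GSS1]. The comparison of gaps with central intervals in §6 comes from [L1], and §7 adapts Denjoy's example.

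**3.** We do not determine the largest admissible $\ell_0$. Our $\ell_0-2$ is effective but very small. Wild attractors exist for large $\ell$ [BKNS]. For the Fibonacci map, computer-assisted work [DG] finds none at $\ell=3.8$ and one at $\ell=5.1$. We also do not cover maps known only to be $C^2$ with $f''(c)\ne0$, since for these $\phi$ may be merely $C^1$.

**Notations and conventions.** Intervals are open unless written otherwise, and $B(R)=(-R,R)$. The Poincaré density of $J=(a,b)$ is
$$p_J(x)=\frac1{x-a}+\frac1{b-x}.$$
The *distortion* of a diffeomorphism is the ratio of the supremum to the infimum of the modulus of its derivative. The level $n$ is always assumed large. We write $a\succ b$, or $b\prec a$, if $a\ge(1-o(1))b$ as $n\to\infty$. Constants $C$ may depend on $f$ unless they are called absolute.

## §2. The principal nest.

After enlarging the interval and making a $C^2$ change of coordinate, we may assume the following. The interval has length 1, its boundary is mapped into itself, $c=0$, and $f(x)=v-|x|^\ell$ on a neighborhood $V$ of $0$.

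A symmetric interval $T\ni0$ is *nice* if the orbit of $\partial T$ never enters $T$ [Ma]. Its *pull-backs of depth $k$* are the components of $f^{-k}T$. If two pull-backs meet, the deeper one lies inside the other.

**Known facts.** We use three results about $C^2$ maps of any order, with $c$ not periodic.

(F1) There are arbitrarily short nice intervals. The diffeomorphic pull-backs of an interval $T\ni c$ become uniformly short as $|T|\to0$. See [MS, Ch. IV] and [GSS1, §3].

(F2) *Real bounds* [SV, Theorem A]. If $c$ is recurrent and $I^0$ is short, there is $\theta<1$ such that $|I^{j+1}|\le\theta|I^j|$ whenever the first return of $c$ to $I^{j-1}$ lies outside $I^j$.

(F3) For almost every $x$, the set $\omega(x)$ is a periodic orbit, a cycle of intervals, a solenoidal set or a wild attractor. See [SV] and [BJ, §2.2].

Fact (F3) also holds for periodic $c$, and it reduces the Theorem on the Attractor to Theorem A. In §§2–6 the map $f$ is as in Theorem B.

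**Levels.** Let $T_0$ be a short nice interval with closure in $V$. Given $T_n=B(u_n)$, let $g=g_n$ be its first return map and $K_n=B(e_n)$ its central domain. Put $x_n=g(0)=f^{\tau_n}(0)$.

When working on level $n$, we renumber the nest so that $I^0=T_n$ and $I^1=K_n$. Let $m\ge1$ be the first index with $x_n\notin I^m$, so that $T_{n+1}=I^m$. This index exists, since otherwise $\bigcap I^j$ would be a periodic interval of large period. By (F2), $\mu_n\le\nu_n\le\theta$ for $n\ge 1$. Put
$$r_n=\min\{|f^j(0)|:0<j<\tau_{n+1}\},\qquad\text{so that}\quad u_{n+1}\le r_n\le|x_n| .$$

**Regular branches.** For $1\le j<m$, the map $g$ carries each component of $I^j\setminus I^{j+1}$ diffeomorphically onto a component of $I^{j-1}\setminus I^j$. So a point of $I^j\setminus I^{j+1}$, $0\le j<m$, moves away from $0$ during $j$ returns. Its next return, if there is one, is through a non-central domain. We call these $j+1$ returns a *passage*. The passage is *plain* if $j=0$.

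**Lemma 2.1.** *The interval $T_n$ pulls back diffeomorphically along any passage, and along any first landing in $T_n$. The resulting pull-backs of positive depth avoid $T_{n+1}$ and have total length at most 2.*

**Proof.** Only the length needs comment. The pull-backs along a first landing, or along a non-central return, are pairwise disjoint. During the $j$ central returns of a passage, the pull-backs lying in $K_n$ belong to different sets $I^i\setminus I^{i+1}$. Their images are therefore disjoint parts of the landing domain containing $v$. So these $j$ returns contribute a second disjoint family. ∎

A *regular branch of level $n$* is an inverse branch $\Phi$, defined on $T_n$, of a first landing in $T_n$ followed by finitely many passages. Either part may be trivial. The inverse of every first landing in $T_{n+1}$ extends to a regular branch of level $n$.

In particular, there is a regular branch of level $n$ with $\Phi(x_{n+1})=v$. The interval $\hat K_{n+1}=f^{-1}\Phi(T_n)$ is a pull-back of $T_n$ of depth $\tau_{n+1}>m\tau_n$. Hence
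$$K_{n+1}\subset\hat K_{n+1}\subset T_{n+1}.\tag{2-1}$$

**Extension of the returns.** Let $z$ lie in a non-central return domain of $T_n$, and let $\Phi$ be the regular branch of level $n-1$ which takes $g(z)$ back to $f(z)$. Put $h_z=v-\Phi$. The inverse of $g$ at $z$ is then $\pm h_z^{1/\ell}$. Let $R(z)\le u_{n-1}$ be the largest $R$ such that $0<h_z<u_n^\ell$ on $B(R)$.

**Lemma 2.2.** $R(z)\ge r_{n-1}$.

**Proof.** Let $k$ be the return time of $z$. If $h_z(y)=0$, then $y=f^k(0)$. By regularity, $f^j(0)\notin T_n$ for $0<j<k$. Also $y\notin T_n$, since the domain is non-central. So $k<\tau_n$ and $|y|\ge r_{n-1}$.

If $h_z(y)=u_n^\ell$, then $y$ belongs to the orbit of $\partial T_n$. This orbit never enters the interval which immediately precedes $T_n$ in the principal nest. That interval contains $x_{n-1}$, so again $|y|\ge r_{n-1}$. ∎

## §3. The Schwarz lemma in class $C^2$.

**Lemma 3.1.** *If $F$ is a $C^2$ diffeomorphism on $J$, then*
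$$p_J(x)\le p_{FJ}(Fx)\,|F'(x)|+\tfrac12\operatorname{osc}_J(F''/F').$$

**Proof.** Let $J=(a,b)$ and $N_-\le F''/F'\le N_+$. Then
$$|F(b)-F(x)|\le|F'(x)|\int_0^{b-x}e^{N_+s}ds .$$
Since $s/(e^s-1)\ge1-s/2$ for all real $s$, this gives the first of the inequalities
$$\frac{|F'(x)|}{|F(b)-F(x)|}\ge\frac1{b-x}-\frac{N_+}2,\qquad \frac{|F'(x)|}{|F(x)-F(a)|}\ge\frac1{x-a}+\frac{N_-}2 .$$
The second is symmetric. Add the two. ∎

For $F=f$ and $J\subset V\setminus\{0\}$ the error term can be omitted, because the power map has negative Schwarzian derivative.

**Iterates.** Suppose that $T_n$ or $T_{n-1}$ pulls back diffeomorphically along an orbit $y_0,\dots,y_k=y$. Let $J\ni y$ be a subinterval of it, with pull-backs $J_j\ni y_j$. Put
$$w_j=|Df^{k-j}(y_j)|^{-1},\qquad S=\sum_{j<k,\ y_j\notin T_0}w_j .$$
The function $f''/f'$ is uniformly continuous away from $0$. So Lemma 3.1 and (F1) give numbers $\zeta_n\to0$ such that
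$$w_j\,p_{J_j}(y_j)\le p_J(y)+\zeta_nS,\qquad 0\le j\le k.\tag{3-1}$$

Suppose also that the pull-backs of one component of $J\setminus\{y\}$ have lengths $l_j$ with $\sum_{j<k} l_j\le2$. Since $p_{J_j}(y_j)\ge1/l_j$, summing (3-1) gives $S\le2(p_J(y)+\zeta_nS)$. Thus in this case
$$S\le4p_J(y).\tag{3-2}$$

**Lemma 3.2 (Schwarz lemma).** *There are $\eta_n\to0$ such that for every regular branch $\Phi$ of level $n$ and all $y\in J\subset T_n$,*
$$p_{\Phi J}(\Phi y)\,|\Phi'(y)|\le p_J(y)+\eta_n\,p_{T_n}(y).\tag{3-3}$$

**Proof.** Write $T=T_n$ and $u=u_n$. By (3-1), it suffices to show that $S\le Cp_T(y)$.

Let $z_0$ be the first landing point of $\Phi(y)$ in $T$, and let $z_1,\dots,z_t=y$ be the ends of the successive passages. Let $W_i$ be the weight $w_j$ at $z_i$, and put $P_i=W_i\,p_T(z_i)$. Let $S_i$ be the part of $S$ coming from the piece of orbit that ends at $z_i$. By Lemma 2.1 and (3-2), $S_i\le4P_i$.

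The inverse of a passage maps $T$ into a component of $T\setminus\{0\}$. Moreover,
$$p_{(0,u)}(|z|)-p_T(z)=\frac{u}{|z|(u+|z|)}\ge\frac1{2u}.$$
So (3-1) gives
$$\Delta_i:=P_{i+1}-P_i+\zeta_nS_{i+1}\ge W_i/(2u),\qquad 0\le i<t .$$
The same lower bound holds for $\Delta_t:=P_t=p_T(y)$. By telescoping, $\sum\Delta_i\le2p_T(y)+\zeta_nS$. We now bound each $S_i$.

*Case 1. The piece is the first landing or a plain passage.* Apart from a possible first step from $T$, it is a first landing in $T$. So its inverse extends to $T_{n-1}$. If, say, $z_i\ge0$, apply (3-2) with $J=(-u,u_{n-1})$ and the component $(-u,z_i)$. Since $u\le\theta u_{n-1}$, we get $S_i\le CW_i/u\le C\Delta_i$.

*Case 2. The piece is a passage which is not plain.* Then $|z_{i-1}|\le\theta u$, so $P_{i-1}\le CW_{i-1}/u\le C\Delta_{i-1}$. Hence $S_i\le4P_i\le4(P_{i-1}+\Delta_{i-1})\le C\Delta_{i-1}$.

Summing gives $S\le C(p_T(y)+\zeta_nS)$, and $C\zeta_n\le1/2$ for large $n$. ∎

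Inequality (3-3) persists if $\Phi$ is followed by a branch of $f^{-1}$ with values in $V\setminus\{0\}$, on any interval where this composition is defined.

**Lemma 3.3 (Koebe principle).** *Let a $C^2$ diffeomorphism $\Phi$ satisfy (3-3) with $B(R)$ in place of $T_n$, and with $\eta_n\le1/2$. Then $|\Phi''/\Phi'|\le3p_{B(R)}$. Its distortion on $B(sR)$ is therefore at most $\big(\frac{1+s}{1-s}\big)^6$.*

**Proof.** Take $J=(y-t,R)$ and let $t\to0$. Since
$$\frac{\Phi'(y)}{\Phi(y)-\Phi(y-t)}=\frac1t+\frac{\Phi''(y)}{2\Phi'(y)}+o(1),$$
we get $\Phi''/\Phi'\le2(1+\eta_n)p_{B(R)}$. The lower bound is symmetric. ∎

## §4. Decay of geometry.

On level $n$ write $u=u_n$ and $p=p_{T_n}$. Let
$$q(z)=\frac{\ell}{|z|\,(1-|z/u|^\ell)}$$
be the pull-back by $f$ of the Poincaré density of $(v-u^\ell,v)$. Put $\gamma=\min(1,\ell/2)$. For $s=|z|/u$ we have
$$\frac{q(z)}{p(z)}=\frac{\ell(1-s^2)}{2s(1-s^\ell)}\ge s^{-\gamma}.\tag{4-1}$$
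For $\ell\ge2$ this holds because $(1-s^\ell)/\ell$ decreases with $\ell$. For $\ell\le2$ and $s=e^{-t}$, the ratio equals $s^{-\ell/2}\,\frac{(\ell/2)\sinh t}{\sinh(\ell t/2)}$, and $\sinh$ is convex on $[0,\infty)$.

For a point $z=f^t(0)$ of the critical orbit, put $A(z)=|Df^{t-1}(v)|$, and let $A_n=A(x_n)$. Let $x'=g^{m-1}(x_n)\in T_n\setminus K_n$ be the point where the critical orbit leaves the cascade, and let $x''=g(x')$.

**Cascades of central returns.**

**Lemma 4.1.** $A(x')\,q(x')\succ A_n\,q(x_n)$.

**Proof.** We may assume $m\ge2$. Put $a_j=|g^j(0)|$, so that $a_1<\dots<a_{m-1}<e_n\le a_m$.

If the return is *low*, that is $0\notin g(K_n)$, put $a_0=0$. If it is *high*, define $a_0\in(0,a_1)$ by $g(a_0)=-x_n$. In both cases, for $1\le j<m$, the map $|g|$ carries $(a_{j-1},e_n)$ diffeomorphically onto $(a_j,u)$, and $a_j$ to $a_{j+1}$.

Let $G$ be this map in the coordinate $X=|x|^\ell$. Put $X_j=a_j^\ell$, $E=e_n^\ell$ and $U=u^\ell$. Up to isometries, $G$ is the inverse of a regular branch of level $n-1$, followed by the power map.

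The error in (3-3) at the point $\pm a_{j+1}$ is at most $C\eta_{n-1}/u$, whereas $p_{(a_j,u)}(a_{j+1})\ge1/(a_{j+1}-a_j)$. Hence
$$(1+\delta_j)\,G'(X_j)\,p_{(X_j,U)}(X_{j+1})\ge p_{(X_{j-1},E)}(X_j),\qquad \delta_j=C\eta_{n-1}\frac{a_{j+1}-a_j}{u}.$$
This says exactly that $(1+\delta_j)Q_{j+1}\ge Q_j$, where
$$Q_j=DG^{j-1}(X_1)\,\frac{E-X_{j-1}}{(X_j-X_{j-1})(U-X_j)} .$$
Since $\sum\delta_j\le C\eta_{n-1}$, we obtain
$$Q_j\succ Q_1,\qquad 1\le j\le m.\tag{4-2}$$
Finally, $X_1\le E\le X_m$ implies
$$Q_1\ge\frac{E}{X_1(U-X_1)},\qquad Q_m\le DG^{m-1}(X_1)\frac{E}{X_m(U-X_m)} .$$
So $DG^{m-1}(X_1)\,p_{(0,U)}(X_m)\succ p_{(0,U)}(X_1)$, which is the claim. ∎

**The main inequality.**

**Lemma 4.2.**
$$A_{n+1}\,p(x_{n+1})\succ\frac{r_{n-1}}{u_n}\Big(\frac{u_n}{r_n}\Big)^{\gamma}A_n\,p(x_n).$$

**Proof.** Let $z\in T_n\setminus K_n$ be a point of the critical orbit. Apply Lemma 3.2 on level $n-1$ with $J=B(R(z))$. We have $h_z(J)\subset(0,u^\ell)$, and $p_{B(R)}\le(u/R)\,p$ on $T_n$ for $R\ge u$. Therefore
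$$A(gz)\,p(gz)\succ\frac{R(z)}{u}\,A(z)\,q(z).\tag{4-3}$$

The orbit from $x''$ to $x_{n+1}$ consists of passages, possibly none. We claim that
$$A_{n+1}\,p(x_{n+1})\succ\pi_n\,A(x'')\,p(x''),\tag{4-4}$$
where $\pi_n=1$ if $r_n=|x_n|$, and $\pi_n=(u/r_n)^\gamma$ otherwise.

In the first case this is Lemma 3.2 with $J=T_n$. In the second case $r_n=|z|$, where $z$ is the starting point of one of these passages, because the distance to $0$ grows during central returns. Apply Lemma 3.2 twice:

- The branch taking $z$ back to $x''$ maps $T_n$ into itself. So $A(z)p(z)\succ A(x'')p(x'')$.
- The branch taking $x_{n+1}$ back to $f(z)$ maps $T_n$ into $(v-u^\ell,v)$. So $A_{n+1}p(x_{n+1})\succ A(z)q(z)$.

Now (4-1) gives (4-4).

Combine Lemma 4.1, inequality (4-3) for $z=x'$, Lemma 2.2 and (4-4). It remains to note that $\pi_n\,q(x_n)\ge(u/r_n)^\gamma p(x_n)$ in both cases, by (4-1). ∎

**Relations between the parameters.** Assume $\ell\le2+\epsilon\le3$, and put
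$$\Theta_n=A_n\,p_{T_n}(x_n)\,u_n^\ell\Big(\frac{r_{n-1}}{u_n}\Big)^\gamma,\qquad Z_{n+1}=A_{n+1}\,p_{T_n}(x_{n+1})\,u_n\,u_{n+1}^{\ell-1}.$$

**Lemma 4.3.** *There is an absolute increasing function $D:[0,1)\to(0,\infty)$ such that*
$$\Theta_{n+1}\succ\mu_n^{\epsilon}\,\big(1+\mu_{n+1}^2(1-\mu_n)\big)\,\Theta_n,\tag{4-5}$$
$$\Theta_{n+1}\ge Z_{n+1}\succ1/\mu_n,\tag{4-6}$$
$$\nu_{n+1}^\ell\le D(\mu_n)/Z_{n+1}\prec D(\mu_n)\,\Theta_n^{-1/3}.\tag{4-7}$$

**Proof.** Since $r_{n-1}\ge u_n$, Lemma 4.2 gives
$$Z_{n+1}\succ(u_n/r_n)^\gamma\mu_n^{\ell-1}\,\Theta_n.\tag{4-8}$$
With $\xi=|x_{n+1}|/u_{n+1}\ge\mu_{n+1}$, the definitions give
$$\frac{\Theta_{n+1}}{Z_{n+1}}=\Big(\frac{r_n}{u_{n+1}}\Big)^\gamma\,\frac{1-\mu_n^2\xi^2}{1-\xi^2}.$$
The last fraction is at least $1+\mu_{n+1}^2(1-\mu_n)$. As $\ell-1-\gamma\le\epsilon$, we get (4-5) and the first half of (4-6).

Let $\Phi$ be the regular branch with $\Phi(x_{n+1})=v$, so that $|\Phi'(x_{n+1})|=1/A_{n+1}$. By (2-1), $p_{\Phi T_n}(v)\ge u_{n+1}^{-\ell}$. So Lemma 3.2 gives the second half of (4-6).

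By Lemma 3.3,
$$e_{n+1}^\ell\le|\Phi(T_{n+1})|\le\Big(\frac{1+\mu_n}{1-\mu_n}\Big)^6\,\frac{2u_{n+1}}{A_{n+1}} .$$
Together with $Z_{n+1}\le2A_{n+1}u_{n+1}^{\ell-1}/(1-\mu_n^2)$, this gives the first half of (4-7). Multiplying (4-8) by the square of the second inequality in (4-6) gives $Z_{n+1}^3\succ\Theta_n$, which is the second half. ∎

**Proof of Theorem B(i).** We may assume $\beta<1/2$. Choose $\delta\in(0,1/2)$ with $2D(1/2)(4\delta)^{1/3}\le\beta^3$, and put $\epsilon=\delta^3/4$. If $\mu_n\ge\delta$, then $\mu_n^\epsilon\ge1-\delta^2(1-\mu_n)/4$. By (4-5), (4-6) and $\mu_n\le\theta$, each step is of one of three kinds:

(a) $\mu_n,\mu_{n+1}\ge\delta$. Then $\Theta_{n+1}\ge(1+b)\Theta_n$, where $b=\delta^2(1-\theta)/4$.

(b) $\mu_n\ge\delta>\mu_{n+1}$. Then $\Theta_{n+1}\ge\Theta_n/2$.

(c) $\mu_n<\delta$. Then $\Theta_{n+1}\ge1/(2\delta)$.

A step of kind (b) is always followed by one of kind (c). So if (c) occurs only finitely often, then $\Theta_n\to\infty$, and $\nu_n\to0$ by (4-7).

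Otherwise $\Theta_n\ge1/(4\delta)$ for all large $n$, and $\mu_n\le1/2$ for arbitrarily large $n$. For such $n$, inequality (4-7) gives $\mu_{n+1}\le\nu_{n+1}\le\beta$. By induction this persists on all later levels. ∎

## §5. The rate of decay.

Let $\ell=2$. We know that $\nu_n\to0$. Put
$$\sigma_n=A_nr_{n-1},\qquad\chi_n=\sigma_{n+1}/\sigma_n .$$
We have $p\ge2/u$ everywhere and $p(x_{n+1})\sim2/u$. So Lemma 4.2 gives $\chi_n\succ1$. We will show that on average $\chi_n$ is at least 2.

**The cascade again.** Let
$$L_n=\frac{|x_n|}{|x'|}\,|Dg^{m-1}(x_n)|=\prod_{j=1}^{m-1}\frac{a_j|g'(a_j)|}{a_{j+1}} .$$

**Lemma 5.1.** *We have $L_n\succ1$. If the return is high, then $L_n\ge(3/2)^{m-1}$.*

**Proof.** Let $m\ge2$. By Lemma 3.3 on level $n-1$, uniformly for $t\in K_n\setminus\{0\}$,
$$|g(t)-x_n|\sim A_nt^2,\qquad|t\,g'(t)|\sim2\,|g(t)-x_n|.\tag{5-1}$$
So the $j$th factor of $L_n$ is $\sim2(1+a_1/a_{j+1})$ in the high case, which settles that case. In the low case it is $\sim2(1-a_1/a_{j+1})$.

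Let the return be low. If $a_m\le10e_n$, then $a_m=o(u)$, and Lemma 4.1 gives $L_n\succ1$. Otherwise the last factor is $\succ1.8$, and (5-1) gives $X_{m-2}/X_{m-1}\prec0.1$. By (4-2) with $j=m-1$, the product of the other factors is $\succ1-X_{m-2}/X_{m-1}\succ0.9$. ∎

Note that $A(x')q(x')\ge2A_nL_n/|x_n|$ and $\pi_n/|x_n|\ge1/r_n$. So (4-3) and (4-4) give
$$\chi_n\succ L_n\,R(x')/r_{n-1}\ \ge\ L_n.\tag{5-2}$$
If $x''\notin K_n$, we can use (4-3) for the first passage in the proof of (4-4). This gives
$$\chi_n\succ R(x'')/u_n.\tag{5-3}$$
Finally, put $h=h_{x'}$. By (4-4),
$$\sigma_{n+1}\succ A(x'')\,|x_n|=A_nL_n\,\frac{2h(x'')}{|h'(x'')|}.$$
Since $h>0$ on $B(r_{n-1})$, it follows that
$$\chi_n\succ\frac{2\,(1-|x''|/r_{n-1})}{\text{distortion of $h$ on }B(r_{n-1})}.\tag{5-4}$$

**Exceptional levels.** Fix a small $\delta>0$. Call level $n$ *tight* if $r_{n-1}\le u_n/\delta$. Call it *exceptional* if it is tight and $\max(|x'|,|x''|)>\delta u_n$.

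**Lemma 5.2.** *If neither $n-1$ nor $n$ is exceptional, then $\chi_n\ge2-O(\delta)$.*

**Proof.** Whether or not $n$ is tight, $|x''|\le\delta r_{n-1}$. So it remains to show that the distortion in (5-4) is $1+O(\delta)$. If $r_{n-1}\le\delta u_{n-1}$, this is Lemma 3.3.

Otherwise $|x_{n-1}|>\delta u_{n-1}$. Then $T_n=K_{n-1}$, so all passages on level $n-1$ are plain. This level is not tight, since it is not exceptional. By Lemma 2.2, the inverse $\Gamma$ of each passage maps $B(u_{n-1}/\delta)$ into $T_{n-1}$. By Lemmas 3.2 and 3.3, on $T_{n-1}$ we have
$$|\Gamma'|=O(\delta),\qquad|\Gamma''/\Gamma'|=O(\delta/u_{n-1}).$$
Summing a geometric series, any composition of such maps has distortion $1+O(\delta)$ on $T_{n-1}$. The inverse of a first landing in $T_{n-1}$ has distortion $1+o(1)$. ∎

**Lemma 5.3.** *Along the exceptional levels, $\max(\chi_{n-1},\chi_n)\to\infty$.*

**Proof.** Suppose that $\chi_n$ is bounded along a sequence of exceptional levels. Take $z\in\{x',x''\}$ with $|z|>\delta u_n$, so that $z\notin K_n$. By tightness and (5-2) or (5-3), $R(z)\le Mu_n$ with $M$ fixed.

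We claim that $h_z$ takes the value $u_n^2$ in $T_{n-1}$. If not, it vanishes at an endpoint of $B(R(z))$. Since $h_z(g_nz)=z^2$, Lemma 3.3 then gives $|h_z'|\ge \delta^2u_n/(CM)$ on $B(u_{n-1}/2)$. As $u_{n-1}/u_n\to\infty$, the monotone function $h_z$ exceeds $u_n^2$ after all.

So the pull-back of $T_{n-1}$ along the return of $z$ is not contained in $T_n$. Hence it is one of the intervals $I^j$, $1\le j<m$, of level $n-1$. Its intermediate pull-backs avoid $T_n$, so $j=1$. Thus $g_n(z)=g_{n-1}(z)\in T_n$. The return on level $n-1$ is therefore central and high, and $|x_{n-1}|=R(z)\le Mu_n$.

Applying (5-1) on level $n-1$ at $t=z$ gives $A_{n-1}u_n\le C(M,\delta)$. So the radii $\rho_j$ of these intervals $I^j$ satisfy
$$\rho_{j-1}/u_n\le C(M,\delta)\big(1+(\rho_j/u_n)^2\big).$$
Since $\rho_m=u_n$ and $\rho_0/u_n\to\infty$, the length $m$ of this cascade tends to infinity. By (5-2) and Lemma 5.1, $\chi_{n-1}\to\infty$. ∎

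**Proof of Theorem B(ii).** For large $n$, either $\chi_n\ge2-O(\delta)$, or one of $\chi_{n-2},\chi_{n-1},\chi_n$ exceeds 16. Since always $\chi_n\succ1$, a factor exceeding 16 compensates for the two that follow it. As $\delta$ is arbitrary, $\sigma_n\ge2^{n-o(n)}$.

By (4-7),
$$\nu_n^2\le\frac C{A_nu_n}\le\frac{C}{\mu_{n-1}\sigma_n}.$$
This is the first estimate. By (4-6) and (4-7), also $\nu_n^2\le C\mu_{n-1}$, which gives the second. The third follows by multiplying the inequalities $\mu_{j-1}\mu_j^2\le2^{-j+o(j)}$.

For the quadratic Fibonacci map, the points $x_n$ of the standard nest are the consecutive closest returns. Their ratios are comparable to $2^{-n/3}$ [LM, Theorem 1.3]. Hence $u_n>|x_n|=2^{-n^2/6+O(n)}$. So the third exponent cannot be improved, and therefore neither can the first. ∎

## §6. Absence of wild attractors.

Suppose that $\omega(0)$ is a wild attractor. Then the hypotheses of Theorem B hold. We will reach a contradiction if $\ell\le3$ and $\mu_n\le\beta$ for all large $n$, where $\beta$ is a small absolute constant. By Theorem B(i), this proves Theorem A.

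**Gaps.** Fix a large $N$. The interval $T_N$ has infinitely many return domains. Indeed, $\hat K_N\setminus K_N$ is mapped onto a component of $T_{N-1}\setminus T_N$. If $\Gamma$ is the inverse of a plain passage of level $N-1$, this component contains one of the landing domains $\pm\Gamma^i(T_N)$ for each $i\ge1$.

The minimal set $\omega(0)$ contains no preimage of $\partial T_N$, and by compactness it meets only finitely many return domains. So there is a symmetric pair $H$ of return domains whose closure misses $\omega(0)$.

Let $X$ be the set of points whose orbits accumulate at $0$ and never meet $H$. It is forward invariant, contains $0$, and has positive measure. For $n\ge N$, let $G_n$ be $T_n$ with all return domains meeting $X$ removed. This set is symmetric and misses $K_n$, and $G_N\supset H$. Put
$$G_n^{\pm}=\pm\big(G_n\cap(0,u_n/2)\big),\qquad O_n=|G_n^+|/u_{n+1}.$$

Let $U_n\supset X$ be the union of the first landing domains of $T_n$ that meet $X$, including $T_n$ itself. These sets decrease. Call a regular branch $\Phi$ of level $n$ *occupied* if $\Phi(T_{n+1})$ meets $X$. The intervals $\Phi(T_{n+1})$ with $\Phi$ occupied make up $U_{n+1}$.

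**Lemma 6.1.** *For occupied $\Phi$, the sets $\Phi(G_n)$ are pairwise disjoint subsets of $U_n\setminus U_{n+1}$.*

**Proof.** Let $\Phi$ have depth $k$. Clearly $\Phi(T_n)\subset U_n$. For $j<k$, the interval $f^j\Phi(T_n)$ misses $T_{n+1}$. If it meets $T_n$, it lies in a return domain meeting $X$, so it also misses $G_n$. Thus, for a point of $\Phi(G_n\cup T_{n+1})$, the number $k$ is the time of its first visit to $G_n\cup T_{n+1}$. So the point determines $\Phi$. ∎

**Measure estimates.** By Lemma 3.3, there is an absolute $a>0$ such that
$$|\Psi(G_n^\pm)|\ge a\,O_n\,|\Psi(T_{n+1})|\tag{6-1}$$
for every $C^2$ diffeomorphism $\Psi$ on $T_n$ satisfying (3-3). Summing over the occupied branches gives $|U_n\setminus U_{n+1}|\ge aO_n|X|$. Therefore
$$O_n\to0.\tag{6-2}$$

**Lemma 6.2.** *If $\beta$ is small enough, then $O_{N+1}>0$, and $O_{n+1}\ge\min(1,2O_n)$ for $n\ge N$.*

**Proof.** Let $K_{n+1}=B(e)$, $\hat K_{n+1}=B(\hat e)$ and $W=(e,\hat e/2)$. By (2-1), $W\subset(0,u_{n+1}/2)$. By Lemma 3.3, $(e/\hat e)^\ell\le C\mu_n$ with $C$ absolute. So $|W|/e$ is as large as we wish when $\beta$ is small.

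Let $J$ be a return domain of $T_{n+1}$ which meets both $W$ and $X$. Then $f(J)=\Phi(T_{n+1})$ for an occupied branch $\Phi$. The map $f^{\tau_{n+1}}$ carries $(e,\hat e)$ diffeomorphically onto the interior of a component of $T_n\setminus T_{n+1}$. By regularity, $\Phi(T_n)\subset f((e,\hat e))$. So $\Psi=f^{-1}\circ\Phi$ maps $T_n$ into $(e,\hat e)$ and satisfies (3-3).

By Lemma 6.1, the sets $\Psi(G_n)$ belonging to different $J$ are disjoint. They lie in $G_{n+1}$, because $f$ maps every return domain of $T_{n+1}$ meeting $X$ into $U_{n+1}$. One of the two halves of $\Psi(G_n)$ lies between $e$ and $J$, hence in $W$. By (6-1),
$$|G_{n+1}\cap W|\ge aO_n\sum_J|J|\ge aO_n\big(|W|-|G_{n+1}\cap W|\big).$$
Since $u_{n+2}\le e$, we get
$$O_{n+1}\ge\frac{|W|}{2e}\min(1,aO_n)\ge\min(1,2O_n).$$

Now let $n=N$. If there is no such $J$, then $W\subset G_{N+1}$. Otherwise $G_{N+1}\cap W$ contains the $\Psi$-image of a component of $H$. In both cases $O_{N+1}>0$. ∎

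Lemma 6.2 contradicts (6-2). This proves Theorem A. ∎

## §7. Below $C^2$.

We insert a Denjoy set of positive measure into the tent map $\tau(x)=1-|1-2x|$. The set will lie away from the critical point.

The first return map of $\tau$ to $J=(0,1/2)$ has two increasing full branches: $\tau$ on $J_0=(0,1/4)$, and $\tau^3$ on $J_1=(1/4,5/16)$. We replace them by new branches $F_0$ and $F_1$.

**The Cantor set.** Fix an irrational $\rho\in(0,1)$. For each $n\ge1$, replace the point $-n\rho\bmod1$ of $[0,1]$ by a gap $H_n$ of length
$$l_n=\frac1{(n+1)\log^2(n+1)} .$$
The complement of the gaps is a Cantor set $\Omega$ of positive measure, with convex hull $[a,b]$. Rescale and translate so that $[a,b]\subset(1/5,3/10)$ and $1/4\in H_1=(a',b')$. Let $d\in \Omega$ be the point coming from $\rho$.

Rotation by $\rho$ lifts to increasing maps $F_0:[a,a']\to[d,b]$ and $F_1:[b',b]\to[a,d]$, which take $H_{n+1}$ onto $H_n$. Define them by letting the derivative be $1$ on $\Omega$, and
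$$1+6t(1-t)(l_n/l_{n+1}-1)$$
on $H_{n+1}$, where $t\in(0,1)$ is the affine coordinate in the gap. We have $l_n/l_{n+1}-1=O(1/n)=O(l_n^\alpha)$ for each $\alpha<1$. So these maps are $C^{1+\alpha}$ for each $\alpha<1$.

Each of the four remaining intervals in $J_0\cup J_1$ is shorter than the interval it must cover. So we can extend $F_i$ to a diffeomorphism $J_i\to J$ with the same smoothness, which has $F_i'>1$ off $\Omega$ and agrees with the old branch near $\partial J_i$. Put
$$f=F_0\ \text{ on }J_0,\qquad f=\tfrac12+\tfrac14F_1\ \text{ on }J_1,\qquad f=\tau\ \text{ elsewhere}.$$
Then $f^3=F_1$ on $J_1$. Since the rotation is minimal, $\Omega\cup f\Omega\cup f^2\Omega$ is a minimal Cantor set for $f$. It has positive measure.

**Exactness.** Suppose that no iterate of an interval contains $1/2$. Then its orbit splits into steps $F_0$, $F_1$ and $\tau$, because $1/4$ and $5/16$ are preimages of $1/2$. As $\Omega$ is nowhere dense, each step increases the length by an amount bounded below in terms of the initial length. This is impossible. So every interval has an iterate containing some $[0,s]$ with $s>0$, and such an interval eventually covers $[0,1]$.

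Finally, conjugate $f$ by $x\mapsto\sin^2(\pi x/2)$. This is an analytic diffeomorphism of $(0,1)$ which turns $\tau$ into $4x(1-x)$. The resulting map differs from $4x(1-x)$ only on a compact subset of $(0,1/2)$, and it has all the properties required in Theorem C. ∎
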